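\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\hG}{\widehat{\mathcal G}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\D}{\mathsf D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\cost}{\operatorname{cost}}

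\begin{document}
\title{Measured Walls, Invariant Percolation and the Cost of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small{\bf Abstract:}
Gaboriau asked whether the cost of an infinite group always equals one plus its first $\ell^2$-Betti number. We prove that it does for every finitely generated group with an action on a space with measured walls that is proper relative to subgroups having cost one or relative property~(T). Such groups need have neither the Haagerup property nor property~(T). They include all groups acting cocompactly on CAT(0) cube complexes with finite or cost one vertex stabilizers, and hence the finitely related $C'(1/6)$ quotients of free products of Kazhdan groups.

Under the same hypothesis we compute the cost of completing any invariant percolation to a connected graph. We also show that every finitely generated group has a wall structure whose bounded subgroups can be spanned at arbitrarily small cost. The first result rests on a Gaussian field defined by the wall distance, the second on Poisson processes of walls. For arbitrary groups, Gaboriau's question remains open.}
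\end{quote}

\tableofcontents

\section{\bf Introduction and Main Results}

Let $\Gamma$ be an infinite group with identity $o$ and generators $s_1,\dots,s_n$. Its Cayley graph $\G$ has edge set $E=\Gamma\times\{1,\dots,n\}$, where $e=(g,i)$ runs from $e^-=g$ to $e^+=gs_i$. The \emph{density} of a $\Gamma$-invariant random graph on $\Gamma$ is half its expected degree. The \emph{cost} of $\Gamma$ is the infimum of the densities of invariant random graphs that connect all of $\Gamma$; see \cite{G00} and \cite[Proposition 29.5]{KM04}. The basic lower bound involves the first $\ell^2$-Betti number $\beta_1(\Gamma)$.

\begin{maintheorem}[Cost and $\ell^2$-Betti numbers, cf.~\cite{G02}]\label{thm:A}
Every countably infinite group satisfies $\cost(\Gamma)\ge 1+\beta_1(\Gamma)$.
\end{maintheorem}

Gaboriau \cite{G02} asked whether equality always holds. It holds for treeable groups, and for all groups of cost one. The latter include Kazhdan groups, by a theorem of Hutchcroft and Pete \cite{HP20}, as well as higher rank lattices \cite{FMW}, products of infinite groups \cite{Kh} and free Burnside groups of large odd exponent \cite{DSa}; see \cite{Sl} for a further criterion. Poulin and Wr\'obel \cite{PW} proved equality for one-relator groups, and few-relator random groups are treated in \cite{DSb}. The recent example of a group without fixed price \cite{OAI} shows that equality can fail for an individual free action. The question for groups, where one takes the infimum over all actions, is not affected by this example.

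Mukherjee and Recke \cite{MR} build invariant percolations by cutting a Cayley graph along a Poisson sample of measured walls, and characterize the Haagerup property and property~(T) in this way. They use the construction to \emph{disconnect} a group. Here we use measured walls to \emph{connect} a group with as few edges as Theorem~\ref{thm:A} permits.

\subsection{Outline of Main Results and Methods.}

\begin{itemize}
\item[(A)] We prove Gaboriau's formula from an action on a space with measured walls that may be far from proper (Theorem~\ref{thm:cost}). Proper actions, which characterize the Haagerup property, are one extreme case. The trivial action of a Kazhdan group is the other. Our concern is the range between them.
\item[(B)] By iterating a Poisson process of walls, we give every finitely generated group a wall structure whose bounded subgroups are spanned by arbitrarily sparse percolations (Theorem~\ref{thm:cheap}).
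\item[(C)] We identify the cost of completing a given invariant percolation (Theorem~\ref{thm:complete}). This applies to cube complexes, small cancellation products, amalgams and the free uniform spanning forest.
\item[(D)] We do not settle Gaboriau's question for all groups. Section~\ref{sec:outlook} states what our method leaves open.
\end{itemize}

\subsection{Relatively Proper Actions and the Cost Formula.}

Suppose that $\Gamma$ has an invariant action on a space with measured walls (see Section~\ref{sec:walls}). Fix a base point $x_0$, and let $w(g)$ be the measure of the set of walls separating $x_0$ from $gx_0$. For $r\ge0$, let $Z_r$ be the connected component of $o$ in the subgraph of $\G$ induced on $\{g:w(g)\le r\}$.

\begin{definition}\label{def:proper}
The action is \emph{proper relative to} a family $\cH$ of infinite subgroups if every $Z_r$ is contained in a finite product $A_1A_2\cdots A_q$ in which each $A_j$ is a finite set or a member of $\cH$.
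\end{definition}

\begin{theorem}[\bf The Cost Formula]\label{thm:cost}
Let $\Gamma$ be a finitely generated infinite group. Suppose that $\Gamma$ has an invariant action on a space with measured walls that is proper relative to a family $\cH$, and that each $H\in\cH$ has cost one or is such that $(\Gamma,H)$ has relative property~(T). Then
\[
\cost(\Gamma)=1+\beta_1(\Gamma).
\]
\end{theorem}

The members of $\cH$ need not be normal, malnormal or finitely generated. The proof uses them only through the following property.

\begin{definition}\label{def:cheap}
Let $\omega_0$ be an invariant bond percolation on $\G$. An infinite subgroup $H$ is \emph{cheap over $\omega_0$} if for every $\eps>0$ there are a random graph $\eta$ on $\Gamma$ of density at most $\eps$ and, for each coset $v\in\Gamma/H$, a cluster $K(v)$ of $\omega_0\cup\eta$, such that the joint law of $(\omega_0,\eta,(K(v))_v)$ is $\Gamma$-invariant. We call $H$ \emph{cheap} if it is cheap over the empty percolation.
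\end{definition}

A cheap subgroup is cheap over every $\omega_0$, by independent coupling. Conjugates and infinite subgroups of a cheap subgroup are cheap.

\begin{theorem}[\bf Bounded Subgroups are Cheap]\label{thm:cheap}
Every finitely generated infinite group $\Gamma$ has an invariant action on a space with measured walls such that every infinite subgroup on which $w$ is bounded is cheap. In particular, an infinite subgroup $H$ is cheap whenever $(\Gamma,H)$ has relative property~(T).
\end{theorem}

\begin{remark}[\bf Why the Subgroups are not Generated First]
Connecting all cosets of an infinite subgroup costs at least one edge per vertex, and we may need many subgroups. Doing so at the outset can therefore exceed the whole budget $1+\beta_1(\Gamma)$. Instead, the sparse clusters $K(v)$ serve only as relays between other clusters.
\end{remark}

\subsection{Completing an Invariant Percolation.}

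For $F\colon\Gamma\to\mathbb R$ write $dF(e)=F(e^+)-F(e^-)$. Given an invariant bond percolation $\omega_0$ on $\G$, put
\[
\D(\omega_0)=\{dF: dF\in\ell^2(E),\ dF=0\text{ on }\omega_0\},\qquad \beta(\omega_0)=\dim\D(\omega_0).
\]
Here $\dim$ is the von Neumann dimension of Section~\ref{sec:dim}, and $\beta(\emptyset)=1+\beta_1(\Gamma)$.

\begin{theorem}[\bf The Cost of Completion]\label{thm:complete}
Let $\omega_0$ be an invariant bond percolation on $\G$. Suppose that $\Gamma$ has an invariant action on a space with measured walls that is proper relative to a family of subgroups which are cheap over $\omega_0$. Then $\beta(\omega_0)$ is the infimum of the densities of random graphs $\eta$ on $\Gamma$ such that $(\omega_0,\eta)$ is invariant and $\omega_0\cup\eta$ almost surely connects all of $\Gamma$.
\end{theorem}

If each coset of $H$ lies in a cluster of $\omega_0$, then $H$ is cheap over $\omega_0$. Thus Theorem~\ref{thm:complete} also applies with completely arbitrary subgroups. We give three consequences.

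\begin{cor}[\bf Cube Complexes and Small Cancellation]\label{cor:cube}
We have $\cost(\Gamma)=1+\beta_1(\Gamma)$ for a finitely generated infinite group $\Gamma$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\Gamma$ acts cocompactly on a CAT(0) cube complex, and each infinite vertex stabilizer is contained in a subgroup that has cost one or relative property~(T).
\item[(ii)] $\Gamma$ is a $C'(1/6)$ quotient, by finitely many relators, of a free product of finitely many finitely generated groups of cost one.
\end{enumerate}
\end{cor}

A group as in (i) lacks the Haagerup property if it has an infinite Kazhdan stabilizer, and it lacks property~(T) if the complex is unbounded.

\begin{cor}[\bf Amalgams]\label{cor:amalgam}
Let $A$ be any finitely generated group, let $k\ge1$, and let $C$ be a finitely generated group with $A\le C\le A*\mathbb F_k$. Let $B$ be a finitely generated group of cost one containing $C$. Then $G=(A*\mathbb F_k)*_CB$ satisfies $\cost(G)=1+\beta_1(G)$.
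\end{cor}

\begin{cor}[\bf The Free Uniform Spanning Forest]\label{cor:fusf}
Under the hypothesis of Theorem~\ref{thm:cost}, the free uniform spanning forest of $\G$ can be made connected by adding a jointly invariant random graph of arbitrarily small density.
\end{cor}

This answers \cite[Question 10.12]{LP16} for these groups, in the form where the added edges may be long.

\subsection{Ideas of the Proofs.}

We give the edges random heights and inspect them from the bottom up, as in the construction of the free minimal spanning forest \cite{LPS06}. An edge has to be bought if it is the lowest edge of some cut. If all these cuts were finite, they would form a triangular family in $\ell^2(E)$, and their density would be at most $1+\beta_1(\Gamma)$. The difficulty is that they are infinite.

The heights come from a Gaussian field whose covariance is proportional to $\e^{-tw}$ for a small $t>0$; this kernel is also the probability that two points lie in the same cell of the Poisson wall process of \cite{MR}. Because $w$ is bounded on the generators, the field varies slowly, and its level sets are sparse enough to truncate the cuts. Because the covariance decays with $w$, we can lift the field near one edge while hardly changing its law. This confines the relevant part of a cut to a translate of some $Z_r$.

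The set $Z_r$ is still infinite, and here the cheap subgroups enter. We prove a dichotomy (Lemma~\ref{lem:link}): either the cut can be chosen finite inside $Z_r$, or a sparse sprinkling joins the endpoints of the edge through the relays $K(v)$, and the edge need not be bought.

Several ingredients have precedents. Lifting the field is in the spirit of Aizenman and Wehr \cite{AW90}. Sweeping along a slowly varying height from a sparse boundary resembles spatial coupling in coding theory \cite{KRU11}, and Kielak's use of Novikov homology \cite{Ki20}. The dichotomy combines Bowditch's fine graphs \cite{Bo12} with the familiar fact that sprinkling merges clusters that touch infinitely often. The iteration proving Theorem~\ref{thm:cheap} is a Poissonian version of the thinning and union scheme of \cite{HP20}, where Kazhdan groups and normal subgroups with relative property~(T) are treated.

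\subsection{Organization of the Rest of the Article.}

Section~\ref{sec:prelim} collects background and constructs the Gaussian field. Section~\ref{sec:cheap} proves Theorem~\ref{thm:cheap}. Section~\ref{sec:main} proves Theorems~\ref{thm:complete} and~\ref{thm:cost}. The corollaries and open questions are in Section~\ref{sec:apps}.

\section{\bf Preliminaries}\label{sec:prelim}

\subsection{Densities and Dimensions.}\label{sec:dim}

We regard the edges of a graph as oriented, but ignore orientations when speaking of paths and clusters. The density $\dens\eta$ is then the expected number of edges of $\eta$ leaving $o$. An unoriented invariant graph can be oriented by i.i.d.\ labels, so this agrees with the introduction. More generally, for a countable set $I$ and an invariant random $\eta\subset\Gamma\times I$, we put $\dens\eta=\sum_{i}\P[(o,i)\in\eta]$.

All random objects are equivariant functions on a probability space with a measure preserving $\Gamma$-action. For an equivariant random closed subspace $V\subset\ell^2(\Gamma\times I)$ with orthogonal projection $P_V$, let
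\[
\dim V=\sum_{i\in I}\E\big\langle P_V\mathbf 1_{(o,i)},\mathbf 1_{(o,i)}\big\rangle .
\]
This is the von Neumann dimension over the associated crossed product. We use the following standard properties; see \cite{G02} and \cite[Section 10.8]{LP16}.
\begin{itemize}
\item[(D1)] The dimension is monotone, and $\dim\ell^2(\eta)=\dens\eta$. If $V_m\downarrow V$ and $\dim V_1<\infty$, then $\dim V_m\to\dim V$.
\item[(D2)] If $T$ is a bounded equivariant random operator defined on $V$, then $\dim V=\dim\ker T+\dim\overline{TV}$.
\item[(D3)] $\dim\D(\emptyset)=1+\beta_1(\Gamma)$.
\end{itemize}

Enumerate the words in the generators that represent $o$ as $c_1,c_2,\dots$. Let $z(g,j)\in\ell^2(E)$ be the signed indicator of the closed path that starts at $g$ and reads $c_j$. We call this path the \emph{cycle} $(g,j)$. A vector in $\ell^2(E)$ is a gradient if and only if it is orthogonal to every $z(g,j)$. Hence the spaces
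\begin{equation}\label{eq:Dm}
\D_m=\big\{u\in\ell^2(E): u=0\text{ on }\omega_0,\ u\perp z(g,j)\text{ for all }g\in\Gamma,\ j\le m\big\}
\end{equation}
decrease to $\D(\omega_0)$. For $D\subset\Gamma$, we write $\partial D$ for the set of edges in $E$ with exactly one endpoint in $D$.

\subsection{Measured Walls and the Wall Field.}\label{sec:walls}

A \emph{wall} on a set $X$ is a partition of $X$ into two classes. A \emph{space with measured walls} \cite{CMV04} is a set $X$ with a measure $\mu$ on a family of walls, such that the walls separating any two given points form a set of finite measure. An action of $\Gamma$ on $X$ is \emph{invariant} if it permutes the walls measurably and preserves $\mu$. The function $w$ is symmetric and subadditive, so
\[
w(gg')\le w(g)+w^*|g'|,\qquad\text{where } w^*=\max_i w(s_i)
\]
and $|\cdot|$ is the word length.

Following \cite[Sections 3.3 and 3.4]{MR}, discard the walls that do not separate two points of $\Gamma x_0$. This makes $\mu$ $\sigma$-finite. Sample a Poisson process of walls with intensity $t\mu$. Two elements $g,g'$ lie in the same \emph{cell} if no sampled wall separates $gx_0$ from $g'x_0$. This has probability $\varphi_t(g^{-1}g')$, where
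\[
\varphi_t(g)=\e^{-t\,w(g)}.
\]

\begin{lemma}[\bf The Wall Field]\label{lem:field}
For every $t>0$ there is a $\Gamma$-invariant centered Gaussian field $f$ on $\Gamma$ with the following properties.
\begin{enumerate}
\item[(i)] $\E[(f(g)-f(g'))^2]\le 2w(g^{-1}g')$ for all $g,g'\in\Gamma$.
\item[(ii)] For $g\in\Gamma$ and $\kappa>0$, the laws of $f$ and $f+\kappa\,\varphi_t(g^{-1}\,\cdot\,)$ are at total variation distance at most $\kappa\sqrt t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the cells independent standard Gaussian marks. The resulting field has covariance $\varphi_t(g^{-1}g')$, so this kernel is positive definite. Let $f$ be the centered Gaussian field with covariance $t^{-1}\varphi_t(g^{-1}g')$. Then (i) follows from $1-\e^{-x}\le x$.

For (ii), write $f=f(g)\varphi_t(g^{-1}\,\cdot\,)+f'$. The field $f'$ is uncorrelated with $f(g)$, hence independent of it. The shift in (ii) therefore only adds $\kappa$ to $f(g)$, which is a Gaussian variable with standard deviation $t^{-1/2}$.
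\end{proof}

\section{\bf Cheap Subgroups and Relative Property (T)}\label{sec:cheap}

\subsection{Subgroups of Cost One.}

\begin{lemma}\label{lem:costone}
An infinite subgroup $H\le\Gamma$ of cost one is cheap.
\end{lemma}

\begin{proof}
Take a free probability measure preserving action of $H$ of cost at most $1+\eps$, and a set $Y$ of measure at most $\eps$ that meets almost every orbit. By Gaboriau's induction formula \cite[Proposition II.6]{G00}, the orbit relation restricted to $Y$ has unnormalized cost at most $2\eps$. Choose a graphing of it with cost at most $3\eps$.

Identifying the orbit of a random point with $H$, we obtain an $H$-invariant random graph on $H$ of density at most $3\eps$ with a distinguished cluster, namely the points of $Y$. Place independent copies on the cosets of $H$. By $H$-invariance the law does not depend on the choice of coset representatives, so it is $\Gamma$-invariant.
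\end{proof}

\subsection{Iterating a Poisson Process of Walls.}

Call a $\Gamma$-invariant Borel measure $\nu$ on the nonempty subsets $K\subset\Gamma$ \emph{normalized} if $\nu(o\in K)=1$. Such a measure is $\sigma$-finite. The walls $\{K,\Gamma\setminus K\}$, for $K\ne\Gamma$, make $\Gamma$ a space with measured walls, with
\[
w_\nu(g)=2\,\nu(o\in K,\ g\notin K).
\]
Let $\nu_0$ be counting measure on the singletons.

Fix $p>0$ and a normalized $\nu$. Let $\Pi$ be a Poisson process with intensity $p\nu$, and let $\cO$ be the union of its sets. By \emph{components} we mean those of the subgraph of $\G$ induced on $\cO$. Define
\[
(T_p\nu)(\cA)=\frac{1}{1-\e^{-p}}\,\E\big[\#\{\text{components that belong to }\cA\}\big].
\]
Since $\P[o\in\cO]=1-\e^{-p}$, the measure $T_p\nu$ is again normalized.

\begin{lemma}\label{lem:contract}
For each generator $s$ we have $w_{T_p\nu}(s)\le\frac{p}{\e^p-1}\,w_\nu(s)$.
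\end{lemma}

\begin{proof}
Put $a=\nu(o\in K,\ s\notin K)$. Adjacent vertices of $\cO$ lie in the same component, so
\[
(T_p\nu)(o\in K,\ s\notin K)=\frac{\P[o\in\cO,\ s\notin\cO]}{1-\e^{-p}}=\frac{\e^{-p}(1-\e^{-pa})}{1-\e^{-p}}\le\frac{pa}{\e^p-1}.\qedhere
\]
\end{proof}

For an infinite subgroup $H$, call $\nu$ \emph{$H$-diffuse} if $\inf_{\gamma\in H}\nu(\cA\cap\gamma\cA)=0$ for every $\cA$ of finite measure. The measure $\nu_0$ is $H$-diffuse.

\begin{lemma}\label{lem:condense}
Suppose that $\nu$ is $H$-diffuse and $T_p\nu$ is not. Then there are a percolation $\eta$ on $\G$ of density at most $np$ and clusters $K(v)$ of $\eta$, for $v\in\Gamma/H$, with $\Gamma$-invariant joint law.
\end{lemma}

\begin{proof}
We first check that $\Pi$ is ergodic under $H$. Approximate an $H$-invariant event by one that depends only on the restriction of $\Pi$ to a set $\cA$ of finite measure. The restrictions of $\Pi$ to $\cA$ and to $\gamma\cA$ can be coupled with an independent pair, with error probability at most $2p\,\nu(\cA\cap\gamma\cA)$. This can be made arbitrarily small with $\gamma\in H$. Hence the event is independent of itself.

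Put $\nu'=T_p\nu$, and choose $\cA$ of finite measure with $\inf_{\gamma\in H}\nu'(\cA\cap\gamma\cA)>0$. Let $u$ be the element of least norm in the closed convex hull of $\{\mathbf 1_{\gamma\cA}:\gamma\in H\}$ in $L^2(\nu')$. It is $H$-invariant, and it is nonzero because $\langle u,\mathbf 1_\cA\rangle>0$. A suitable superlevel set of $u$ gives an $H$-invariant Borel set $\mathcal B$ with $0<\nu'(\mathcal B)<\infty$.

The number of components belonging to $\mathcal B$ is $H$-invariant and has finite positive mean. By ergodicity it is almost surely a positive integer. Independently for each coset $v=gH$, let $K(v)$ be a uniformly chosen component belonging to $g\mathcal B$. Let $\eta$ consist of the edges with both endpoints in $\cO$. Then $\dens\eta\le n(1-\e^{-p})\le np$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:cheap}]
For each $k\ge1$, Lemma~\ref{lem:contract} provides $j(k)$ such that $\nu_k=T_{1/k}^{\,j(k)}\nu_0$ satisfies $w_{\nu_k}(s_i)\le4^{-k}$ for all $i$. The measure $\sum_{k\ge1}2^k\nu_k$ defines an invariant wall structure on $\Gamma$ with $w=\sum_{k\ge1}2^kw_{\nu_k}$. This is finite on the generators, hence everywhere.

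Suppose that $w$ is bounded on the infinite subgroup $H$. For all large $k$ we then have $w_{\nu_k}\le1$ on $H$, that is,
\[
\nu_k(o\in K,\ \gamma\in K)\ge\tfrac12\qquad\text{for all }\gamma\in H.
\]
So $\nu_k$ is not $H$-diffuse, whereas $\nu_0$ is. At some step of the iteration, therefore, Lemma~\ref{lem:condense} applies with $p=1/k$. Letting $k\to\infty$ shows that $H$ is cheap.

Finally, $w$ is conditionally negative definite \cite{CMV04}. Such functions are bounded on $H$ when $(\Gamma,H)$ has relative property~(T) \cite{J05}.
\end{proof}

\section{\bf The Cost Formula}\label{sec:main}

\subsection{Finite Cuts or Connection by Sprinkling.}

Given subgroups $H_1,\dots,H_k$, form the \emph{coned-off graph} $\hG$ as follows. Start with $\G$, add one vertex for each coset $v\in\Gamma/H_i$ and each $i$, and join this vertex to all elements of $v$. Any finite product of finite sets and subgroups $H_i$ is bounded in $\hG$. Fix $\lambda\in(0,1)$, and let $\xi$ be $\lambda$-Bernoulli bond percolation on $\hG$.

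\begin{lemma}[\bf The Dichotomy]\label{lem:link}
Let $\omega\subset E$ be deterministic and let $a,b\in\Gamma$. Let $Z\subset E$ be a set of edges whose endpoints form a bounded subset of $\hG$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] Almost surely, $a$ and $b$ are connected in $\omega\cup\xi$.
\item[(ii)] There is $D\subset\Gamma$ with $a\in D$ and $b\notin D$ such that $\partial D\cap\omega=\emptyset$ and $\partial D\cap Z$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Call two vertices of $\hG$ equivalent if they are almost surely connected in $\omega\cup\xi$. Let $Q$ be the multigraph obtained from $\hG$ by identifying equivalent vertices and deleting loops.

No two distinct vertices of $Q$ are joined by infinitely many edge-disjoint paths of bounded length. Indeed, one of these paths would almost surely be contained in $\xi$. Since each class is almost surely connected in $\omega\cup\xi$, the two classes would coincide.

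We claim that, for every $m$, any two vertices of $Q$ are joined by only finitely many simple paths of length at most $m$. This is clear if $m=0$ or if the two vertices are equal. Otherwise, take a maximal edge-disjoint family of such paths, which is finite by the previous paragraph. Every path under consideration uses one of the finitely many edges of this family. The parts before and after that edge are simple paths of length less than $m$, so the claim follows by induction.

Suppose now that (i) fails, so that $a$ and $b$ are distinct in $Q$. Let
\[
U=\{x\in Q: d_Q(x,a)\le d_Q(x,b)\}.
\]
Geodesics from $U$ to $a$ stay in $U$, and geodesics from $Q\setminus U$ to $b$ stay in $Q\setminus U$. Let $D$ be the set of elements of $\Gamma$ whose class lies in $U$. Then $a\in D$ and $b\notin D$. Also $\partial D\cap\omega=\emptyset$, because the endpoints of an edge of $\omega$ are equivalent.

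Choose $R$ such that all endpoints of edges in $Z$ are within distance $R$ of $a$ in $\hG$, and hence in $Q$. An edge of $\partial D\cap Z$ joins some $x\in U$ to some $x'\notin U$, with $d_Q(x,a)\le R$ and $d_Q(x',b)<d_Q(x',a)\le R$. It therefore lies on a simple path in $Q$ from $a$ to $b$ of length at most $2R+1$. By the claim there are only finitely many such edges.
\end{proof}

\subsection{The Density of Separable Edges.}\label{sec:sep}

Fix an invariant percolation $\omega_0$, an invariant action on a space with measured walls, and $\eps>0$. Choose parameters in the following order.
\begin{enumerate}
\item Choose $m$ with $\dim\D_m\le\beta(\omega_0)+\eps$, using \eqref{eq:Dm} and (D1). Let $\ell\ge1$ bound the lengths of $c_1,\dots,c_m$.
\item Choose $L$ with $m\ell\,(1+\sqrt{2\ell w^*})/L\le\eps$.
\item Choose $t>0$ with $2nL\sqrt t\le\eps$, and $\delta>0$ with $2n\delta\le\eps$.
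\item Put $r=t^{-1}\log2+\ell w^*$, and for $e\in E$ put $Z(e)=\{y\in E: y^-\in e^-Z_r\}$.
\end{enumerate}
Let $f$ be the field of Lemma~\ref{lem:field} with parameter $t$, and let $(U_e)_{e\in E}$ be i.i.d.\ uniform on $[0,1]$. Take $f$, $(U_e)$ and $\omega_0$ to be independent. The \emph{height} of an edge is
\[
h(e)=f(e^-)+U_e .
\]

For $\omega\subset E$, call $e$ \emph{$\omega$-separable} if there is $D\subset\Gamma$ such that
\[
e\in\partial D,\qquad \partial D\cap\omega=\emptyset,\qquad |\partial D\cap Z(e)|<\infty .
\]
Equivalently, for some finite $F\subset E$ the endpoints of $e$ are not connected in $\omega\cup(Z(e)\setminus F)$. So this is a Borel condition, and it is preserved when $\omega$ decreases. Put
\begin{gather*}
\omega^e(s)=\omega_0\cup\{y\ne e: h(y)\le s\},\\
B^{\pm}=\{e\in E: e\text{ is }\omega^e(h(e)\pm\delta)\text{-separable}\}.
\end{gather*}

\begin{prop}\label{prop:sep}
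We have $\dens B^-\le\beta(\omega_0)+4\eps$.
\end{prop}

\begin{proof}
\emph{Step 1: Creating a gap.} Let $\sigma$ be the supremum of those $s$ for which $e$ is $\omega^e(s)$-separable. It does not depend on $U_e$. If $e\in B^-\setminus B^+$, then $|h(e)-\sigma|\le\delta$, which has probability at most $2\delta$. Hence
\begin{equation}\label{eq:s1}
\dens B^-\le\dens B^++\eps .
\end{equation}

\emph{Step 2: Lifting the field.} Let $B^*$ be the set of edges $e$ that belong to $B^+$ after $f$ is replaced by $f+2L\,\varphi_t((e^-)^{-1}\,\cdot\,)$. This is an invariant random set. By Lemma~\ref{lem:field}(ii), applied separately for each edge leaving $o$,
\begin{equation}\label{eq:s2}
\dens B^+\le\dens B^*+2nL\sqrt t\le\dens B^*+\eps .
\end{equation}
In terms of the original heights, each $e\in B^*$ has a set $D$ such that $e\in\partial D$, the set $\partial D$ avoids $\omega_0$, the set $\partial D\cap Z(e)$ is finite, and
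\begin{equation}\label{eq:gap}
h(y)>h(e)+\delta+2L\big(1-\varphi_t((e^-)^{-1}y^-)\big)\qquad\text{for all }y\in\partial D\setminus\{e\}.
\end{equation}

\emph{Step 3: Windows.} Let $\theta$ be an independent uniform variable on $[0,1]$, fixed by the action of $\Gamma$. The \emph{window} of an edge $y$ is $\lfloor h(y)/L+\theta\rfloor$. Call a cycle $(g,j)$ with $j\le m$ \emph{split} if the edges it traverses do not all have the same window.

By Lemma~\ref{lem:field}(i), two edges $y,y'$ of such a cycle have different windows with probability at most
\[
\E|h(y)-h(y')|/L\le(1+\sqrt{2\ell w^*})/L .
\]
So the split cycles have density at most $\eps$. Let $V$ be the space of $u\in\ell^2(E)$ that vanish on $\omega_0$ and are orthogonal to $z(g,j)$ for all unsplit cycles with $j\le m$. Pairing with the split cycles is a bounded operator on $V$ with kernel $\D_m$. By (D1) and (D2),
\begin{equation}\label{eq:s3}
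\dim V\le\dim\D_m+\eps\le\beta(\omega_0)+2\eps .
\end{equation}

\emph{Step 4: Truncating the cuts.} Fix $e\in B^*$ and a set $D$ as in Step 2. Let $M$ be the set of edges of $\partial D$ that have the same window as $e$. Each $y\in M$ has $h(y)<h(e)+L$. By \eqref{eq:gap} it satisfies $\varphi_t((e^-)^{-1}y^-)>1/2$, that is,
\begin{equation}\label{eq:near}
w((e^-)^{-1}y^-)<t^{-1}\log2 .
\end{equation}
Call two edges of $M$ adjacent if a cycle $(g,j)$ with $j\le m$ traverses both. Let $M_0$ be the component of $e$ for this relation.

If $y,y'\in M$ are adjacent, then $y^-$ and $y'^-$ are joined by a path of length at most $\ell$. By \eqref{eq:near}, every vertex $x$ of this path has $w((e^-)^{-1}x)\le r$. It follows by induction that $M_0\subset Z(e)$. Hence $M_0$ is finite.

Let $u_e$ be the restriction of $d\mathbf 1_D$ to $M_0$, extended by zero. Suppose that an unsplit cycle $(g,j)$ with $j\le m$ traverses an edge of $M_0$. Then all its edges in $\partial D$ belong to $M$, and hence to $M_0$. Thus
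\[
\langle u_e,z(g,j)\rangle=\langle d\mathbf 1_D,z(g,j)\rangle=0 .
\]
Cycles that miss $M_0$ are trivially orthogonal to $u_e$. We conclude that
\begin{equation}\label{eq:tri}
u_e\in V,\qquad u_e(e)=\pm1,\qquad u_e(y)=0\ \text{ if }y\ne e\text{ and }h(y)\le h(e)+\delta .
\end{equation}

\emph{Step 5: Counting.} For $i\in\mathbb Z$, let $V_i$ consist of the vectors in $V$ that vanish on $\{h\le i\delta\}$, and let $E_i=\{i\delta<h\le(i+1)\delta\}$. Restriction to $E_i$ is an operator on $V_i$ with kernel $V_{i+1}$. By \eqref{eq:tri}, its range contains $\mathbf 1_e$ for every $e\in B^*\cap E_i$. So (D1) and (D2) give
\[
\dens(B^*\cap E_i)\le\dim V_i-\dim V_{i+1}.
\]
Summing over $i$ yields $\dens B^*\le\dim V$. Together with \eqref{eq:s1}, \eqref{eq:s2} and \eqref{eq:s3}, this proves the proposition.
\end{proof}

\subsection{Proofs of the Main Theorems.}

\begin{proof}[\bf Proof of Theorem~\ref{thm:complete}]
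\emph{Lower bound.} Suppose that $\omega_0\cup\eta$ is connected, and identify the edge $(x,xg)$ with $(x,g)\in\Gamma\times\Gamma$. Choose $a_g>0$ with $\sum_ga_g^2|g|^2<\infty$. The map
\[
dF\longmapsto\big(a_g(F(xg)-F(x))\big)_{(x,g)\in\eta}
\]
from $\D(\omega_0)$ to $\ell^2(\eta)$ is bounded, equivariant and injective. So $\beta(\omega_0)\le\dens\eta$ by (D1) and (D2).

\emph{Upper bound.} Keep the notation of Section~\ref{sec:sep}. By Definition~\ref{def:proper}, there are finitely many subgroups $H_1,\dots,H_k$, cheap over $\omega_0$, such that $Z_r$ is bounded in the corresponding graph $\hG$. Then the endpoints of the edges in each $Z(e)$ also form a bounded set.Apply Definition~\ref{def:cheap} to each $H_i$ with $\eps/k$, conditionally independently given $\omega_0$. This gives a graph $\eta_1$ of density at most $\eps$, and a cluster $K(v)$ of $\omega_0\cup\eta_1$ for every added vertex $v$ of $\hG$. Take these objects independent of $h$ given $\omega_0$. Let $\xi$ be $\lambda$-Bernoulli percolation on $\hG$, independent of everything else, where $(n+k)\lambda\le\eps$.

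We convert $\xi$ into a graph $\eta_2$ on $\Gamma$. Keep the edges of $\xi\cap E$. Replace each edge of $\xi$ between $x\in\Gamma$ and an added vertex $v$ by an edge from $x$ to the first point of $K(v)$ in the sequence $xg_1,xg_2,\dots$, where $(g_i)$ is a fixed enumeration of $\Gamma$. The rule is equivariant, and $\dens\eta_2\le\eps$. For any $\omega\subset E$, elements of $\Gamma$ that are connected in $\omega\cup\xi$ are connected in $\omega\cup\omega_0\cup\eta_1\cup\eta_2$.

Choose $N$ with $\dens\{h\le-N\}\le\eps$, and put
\[
\eta=B^-\cup\{h\le-N\}\cup\eta_1\cup\eta_2 .
\]
By Proposition~\ref{prop:sep}, $\dens\eta\le\beta(\omega_0)+7\eps$. It remains to prove that $\omega_0\cup\eta$ is connected.

Condition on $(\omega_0,h)$. For $e\notin B^-$, apply Lemma~\ref{lem:link} to the endpoints of $e$, with $\omega=\omega^e(h(e)-\delta)$ and $Z=Z(e)$. Alternative (ii) is excluded by the definition of $B^-$. So, almost surely,
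\begin{equation}\label{eq:ind}
\text{the endpoints of every }e\notin B^-\text{ are connected in }\omega^e(h(e)-\delta)\cup\xi .
\end{equation}
We show by induction on $j\ge0$ that the endpoints of every edge with $h(e)\le-N+j\delta$ are connected in $\omega_0\cup\eta$. If $j=0$ or $e\in B^-$, then $e$ itself belongs to $\eta$. Otherwise, each edge of $\omega^e(h(e)-\delta)$ lies in $\omega_0$ or has height at most $-N+(j-1)\delta$, so \eqref{eq:ind} and the induction hypothesis give the claim. Since $\G$ is connected, so is $\omega_0\cup\eta$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:cost}]
By Lemma~\ref{lem:costone} and Theorem~\ref{thm:cheap}, all members of $\cH$ are cheap. Apply Theorem~\ref{thm:complete} with $\omega_0=\emptyset$, and use (D3).
\end{proof}

\section{\bf Applications to Concrete Examples}\label{sec:apps}

\subsection{Cube Complexes and Small Cancellation Products.}

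The hyperplanes of a CAT(0) cube complex, with counting measure, make its vertex set a space with measured walls. The wall distance is the distance in the $1$-skeleton \cite{Sa95}.

\begin{lemma}\label{lem:cube}
A cocompact action on a CAT(0) cube complex is proper relative to the family of infinite vertex stabilizers.
\end{lemma}

\begin{proof}
Let $x_0,\dots,x_q$ represent the vertex orbits, with stabilizers $H_0,\dots,H_q$. There are finitely many orbits of oriented edges. So there is a finite $F\subset\Gamma$ such that $g\in H_iFH_j$ whenever $x_i$ is adjacent to $gx_j$. Follow an edge path from $x_0$ to $gx_0$. This shows that $\{g:w(g)\le r\}$ lies in a finite product of copies of $F\cup\{o\}$ and of the $H_i$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:cube}]
Part (i) follows from Lemma~\ref{lem:cube} and Theorem~\ref{thm:cost}. For part (ii) we use a theorem of Einstein and Ng \cite{EN}, which builds on \cite{MS17}. A finitely related $C'(1/6)$ quotient of a free product acts relatively geometrically, with respect to the factors, on a CAT(0) cube complex. In particular the action is cocompact, and each infinite vertex stabilizer is contained in a conjugate of a factor. So part (i) applies.
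\end{proof}

\subsection{Amalgams.}

\begin{proof}[\bf Proof of Corollary~\ref{cor:amalgam}]
Put $\Gamma=A*\mathbb F_k$, and choose generators of $\Gamma$ that include generators of $C$. Let $\omega_C$ be the deterministic percolation formed by the edges labelled by the latter. Its clusters are the cosets of $C$.

The group $\Gamma$ acts cocompactly on a tree whose vertex stabilizers are the conjugates of $A$. If $A$ is infinite, it is cheap over $\omega_C$, with $K(gA)=gC$. By Lemma~\ref{lem:cube} and Theorem~\ref{thm:complete}, there is an invariant graph on $\Gamma$ of density at most $\beta(\omega_C)+\eps$ that completes $\omega_C$ to a connected graph.

Place independent copies of this graph on the cosets of $\Gamma$ in $G$. On the cosets of $B$, place independent invariant connected graphs of density at most $1+\eps$. The latter connect each coset of $C$, so the union is connected. Thus $\cost(G)\le1+\beta(\omega_C)$.

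Now generate $G$ by the generators of $\Gamma$ together with generators of $B$. On the space of $\ell^2$-gradients of this Cayley graph, consider restriction to the $B$-edges. Its kernel contains every vector that vanishes on the $B$-edges and restricts to an element of $\D(\omega_C)$ on each coset of $\Gamma$, because such a vector is orthogonal to all defining relations of the amalgam. So the kernel has dimension at least $\beta(\omega_C)$.

Since $B$ is infinite, a function in $\ell^2(G)$ is determined by its gradient on the $B$-edges. So the closure of the range has dimension at least $1$. By (D2) and (D3),
\[
1+\beta_1(G)\ge1+\beta(\omega_C)\ge\cost(G),
\]
and Theorem~\ref{thm:A} gives equality.
\end{proof}

\subsection{The Free Uniform Spanning Forest.}

\begin{proof}[\bf Proof of Corollary~\ref{cor:fusf}]
The free uniform spanning forest $\mathfrak F$ is the determinantal process associated with the subspace $W=\D(\emptyset)$ of $\ell^2(E)$; see \cite[Chapter 10]{LP16}. By a theorem of Lyons \cite[Theorem 7.11]{L03}, the vectors $P_W\mathbf 1_e$ with $e\in\mathfrak F$ almost surely span a dense subspace of $W$. So no nonzero element of $W$ vanishes on $\mathfrak F$, and $\beta(\mathfrak F)=0$. Now apply Theorem~\ref{thm:complete}.
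\end{proof}

\subsection{Outlook and Open Questions.}\label{sec:outlook}

Consider the wall structure of Theorem~\ref{thm:cheap}, or its sum with any other. All of its infinite bounded subgroups are cheap. By Theorem~\ref{thm:complete}, Gaboriau's formula holds as soon as each set $Z_r$ is covered by a finite product of finite sets and bounded subgroups. A counterexample must therefore contain bounded connected \emph{sets} that subgroups do not account for.

\begin{question}
Does a version of Lemma~\ref{lem:link} hold for arbitrary bounded connected sets of such a wall structure, with $\xi$ replaced by an invariant graph of arbitrarily small density?
\end{question}

By Proposition~\ref{prop:sep}, which assumes nothing about the action, a positive answer would give $\cost(\Gamma)=1+\beta_1(\Gamma)$ for every finitely generated infinite group.

\end{document}
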